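\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\ec}{\varepsilon_\circ}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\nn}[1]{[\![#1]\!]_s}

\begin{document}

\title[Endpoint bounds at turning points]{Endpoint eigenfunction bounds at turning points: Lorentz spaces, orthonormal systems, and general potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The spectral projections of the Hermite operator on $\R^d$, $d\ge2$, are known to satisfy the $L^2$--$L^q$ bound at $q=2(d+3)/(d+1)$ without logarithmic loss. We strengthen this in three directions. The space $L^q$ can be replaced by the Lorentz space $L^{q,2}$, and by no smaller $L^{q,r}$. The $L^q$ bound extends to orthonormal systems with the optimal Schatten exponent. Both estimates hold for all the potentials considered by Koch and Tataru, and more generally for semiclassical symbols of principal type which are uniformly convex in the momentum. In particular, the logarithm in the turning point estimate of Koch, Tataru, and Zworski can be removed.
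\end{abstract}

\maketitle

\section{Introduction}

Let $d\ge2$, and let $V$ be a real potential on $\R^d$ such that
\begin{equation}\label{V}
\nabla^2V\in L^\infty,\qquad V(x)\gtrsim|x|^2\ \text{ and }\ |\nabla V(x)|\gtrsim|x|\quad\text{for large }|x|.
\end{equation}
We write $\Pi^V_\lambda$ for the spectral projection of $-\Delta+V$ to the interval $[\lambda,\lambda+1]$. For $V=|x|^2$ and $\lambda\in2\mathbb N_0+d$, this is the projection $\Pi_\lambda$ onto an eigenspace of the Hermite operator. Our subject is the behavior of these operators at the exponent
\[
q_\circ=\frac{2(d+3)}{d+1}.
\]

Extending work of Karadzhov and Thangavelu, Koch and Tataru \cite{KT} found the size of $\|\Pi_\lambda\|_{2\to q}$ for every $q\ne q_\circ$. Their upper bounds also apply to potentials of the type \eqref{V}; see \cite[Theorem 4]{KT}. At $q=q_\circ$ each dyadic layer along the turning surface $\{V=\lambda\}$ obeys the same bound $\lambda^{-1/(2(d+3))}$, and summing the layers costs $(\log\lambda)^{1/q_\circ}$. Koch and Tataru expected this factor to be unnecessary. Jeong, Lee, and Ryu \cite{JLR} confirmed this for the Hermite operator when $d\ge3$:
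\begin{equation}\label{known}
\|\Pi_\lambda\|_{2\to q_\circ}\sim\lambda^{-\frac1{2(d+3)}}.
\end{equation}
The case $d=2$ was settled in 2026 by the same authors \cite{JLR2} and, independently, by Xie and Zhang \cite{XZ}.

These three papers concern the potential $|x|^2$. The proof in \cite{JLR} starts from Mehler's formula, and that in \cite{XZ} from separation of variables. For general potentials, and in the semiclassical version due to Koch, Tataru, and Zworski \cite[Theorem 7]{KTZ}, the logarithm has to our knowledge remained. It is also present in Nguyen's estimates for orthonormal systems \cite{Ng}, which carry the spectral cluster bounds of Frank and Sabin \cite{FS2} over to turning points.

We remove the logarithm in these settings, and we determine how far \eqref{known} can be improved in the Lorentz scale.

\begin{thm}\label{lorentz}
Let $d\ge2$, $1\le r\le\infty$, and $\lambda\ge2$. If $V$ satisfies \eqref{V}, then
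\[
\|\Pi_\lambda^V\|_{L^2\to L^{q_\circ,r}}\lesssim\lambda^{-\frac1{2(d+3)}}(\log\lambda)^{(\frac1r-\frac12)_+}.
\]
For $V=|x|^2$ and $\lambda\in2\mathbb N_0+d$, the two sides are comparable.
\end{thm}

The estimate \eqref{known} is the case $V=|x|^2$, $r=q_\circ$. Since $q_\circ>2$, the case $r=2$ is strictly stronger. The next theorem also contains the upper bound in \eqref{known}, as the case of a single function.

\begin{thm}\label{ons}
Let $d\ge2$, $\lambda\ge2$, and let $V$ satisfy \eqref{V}. For every orthonormal system $(f_j)$ in the range of $\Pi^V_\lambda$ and all $\nu_j\ge0$,
\[
\Big\|\sum_j\nu_j|f_j|^2\Big\|_{q_\circ/2}\lesssim\lambda^{-\frac1{d+3}}\|\nu\|_{\ell^{(d+3)/(d+2)}}.
\]
For $V=|x|^2$, the exponent $(d+3)/(d+2)$ cannot be increased.
\end{thm}

\subsubsection*{Semiclassical estimate}
Both upper bounds come from one microlocal result. Let $0<h\le1/2$ and $z=(x,\xi)$. Let $p$ be a real symbol, possibly depending on $h$, such that for some $m$
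\begin{equation}\label{class}
|\partial_x^\alpha\partial_\xi^\beta p(z)|\le C_{\alpha\beta}\,h^{-(|\alpha|-2)_+/2}\jb z^m\quad\text{for all }\alpha,\beta.
\end{equation}
This class contains the usual smooth symbols, as well as symbols which are $C^{1,1}$ in $x$ and have been mollified at scale $h^{1/2}$. We write $p^w=p^w(x,hD)$ for the Weyl quantization and $\fS^s$ for the Schatten classes.

\begin{thm}\label{semi}
Let $d\ge2$, $\chi\in C_c^\infty(\R^{2d})$, and $c_0>0$. Suppose that $p$ satisfies \eqref{class} and
\begin{equation}\label{nondeg}
|\nabla_z p|\ge c_0,\quad\partial_\xi^2p\ge c_0I\qquad\text{on }\supp\chi\cap\{|p|\le c_0\}.
\end{equation}
Let $G$ be an operator with $\|G\|_{2\to2}+h^{-1}\|p^wG\|_{2\to2}\le1$. Then, for $1\le r\le\infty$ and $W\in L^{d+3}(\R^d)$,
\begin{align}
\|\chi^wG\|_{L^2\to L^{q_\circ,r}}&\lesssim h^{-\frac{d-1}{2(d+3)}}|\log h|^{(\frac1r-\frac12)_+},\label{semi1}\\
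\|W\chi^wG\|_{\fS^{2(d+3)}}&\lesssim h^{-\frac{d-1}{2(d+3)}}\|W\|_{d+3}.\label{semi2}
\end{align}
\end{thm}

Taking $G$ of rank one gives the quasimode bound
\[
\|\chi^wu\|_{L^{q_\circ,2}}\lesssim h^{-\frac{d-1}{2(d+3)}}\big(\|u\|_2+h^{-1}\|p^wu\|_2\big).
\]
Variable metrics and magnetic potentials are allowed.

\subsubsection*{Localization in velocity}
The decisive observation of \cite{JLR} is that the interaction between layers of depths $\tilde\mu\ll\mu$ gains a power of $\tilde\mu/\mu$. We follow their plan of proving such a gain and then summing. However, we decompose according to the size and direction of the velocity $\partial_\xi p$, rather than the position.

The reason is as follows. If a trajectory goes from $y$ to $x$ in a short time $t$, with initial velocity $w$ and final velocity $v$, then its action satisfies $\partial_t^2S\approx v\cdot w/t$. So the stationary points in $t$ can degenerate only when $v$ and $w$ are nearly orthogonal. We fix the direction of the velocity \emph{before} forming $TT^*$. Then $v$ and $w$ are nearly parallel, however different their lengths, and the degenerate stationary points which occupy most of \cite{JLR} do not occur.

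A related separation of glancing and non-glancing angular modes appears in \cite{XZ}. We take the use of rescaled wave packets from \cite{KT,KT2}, and the duality and interpolation in Schatten classes from \cite{FS,FS2}.

\smallskip
\noindent{\it Organization.} Section 2 reduces the upper bounds to an asymmetric estimate, Proposition \ref{key}. Section 3 derives that estimate from a kernel bound, which is proved in Section 4. Section 5 contains the lower bounds.

\smallskip
\noindent{\it Notation.} Implicit constants may depend on $d$, $V$, the exponents, the cutoff functions, and the constants in \eqref{class} and \eqref{nondeg}. They never depend on $h$, $\lambda$, or the dyadic parameters. We write $\jb z=(1+|z|^2)^{1/2}$, and $\mathcal T(x,y)$ is the kernel of an operator $\mathcal T$.

\section{Reduction to an asymmetric estimate}

\subsection{Negligible operators}
Let $S(m)$ be the class of symbols with $\partial_x^\alpha\partial_\xi^\beta\mathsf b=O(h^{-|\alpha|/2}\jb z^m)$. The substitution $x=h^{1/2}\tilde x$ turns these into standard semiclassical symbols with parameter $h^{1/2}$. So the usual calculus \cite[Chapter 4]{Zw} applies, with a gain of $h^{1/2}$ at each order. Since $\nabla_zp\in S(m)$, the commutator $[p^w,\chi^w]$ is $O(h)$ on $L^2$.

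We call an operator $R$ \emph{negligible} if $\|\jb{hD}R\|_{2\to2}\lesssim h^{1/2}$. Sobolev embedding with real interpolation, and the Kato--Seiler--Simon inequality \cite[Theorem 4.1]{Si}, give
\[
\|\jb{hD}^{-1}\|_{L^2\to L^{q_\circ,1}}\lesssim h^{-\frac d{d+3}},\qquad
\|W\jb{hD}^{-1}\|_{\fS^{d+3}}\lesssim h^{-\frac d{d+3}}\|W\|_{d+3}.
\]
As $\frac12-\frac d{d+3}>-\frac{d-1}{2(d+3)}$, a negligible operator satisfies \eqref{semi1} and \eqref{semi2} in place of $\chi^wG$. The same inequalities dispose of the case $h\sim1$, so we assume throughout that $h$ is small.

\begin{proof}[Proof of the upper bounds in Theorems \ref{lorentz} and \ref{ons}]
We assume Theorem \ref{semi}. Let $\tilde V$ be the convolution of $V$ with an even bump function of integral one. Then $\tilde V-V$, $\nabla(\tilde V-V)$, and $\partial^\alpha\tilde V$ for $|\alpha|\ge2$ are bounded. Put $h=1/\lambda$ and
\[
p=|\xi|^2+h\tilde V(h^{-1/2}x)-1.
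\]
This symbol satisfies \eqref{class} with $m=2$. If $|p|\le1/4$ and $|\xi|\le1/2$, then $|x|\gtrsim1$, and hence $|\partial_xp|\gtrsim1$. Thus \eqref{nondeg} holds for any $\chi$.

Let $G$ be the conjugate of $\Pi^V_\lambda$ by the dilation $f\mapsto\lambda^{d/4}f(\sqrt\lambda\,\cdot)$. Then $\|p^wG\|_{2\to2}\lesssim h$. Also $\|\jb{hD}G\|_{2\to2}\lesssim1$, because $V$ is bounded below. Choose $\chi=1$ on a ball outside which $p\gtrsim\jb z^2$. Then
\[
1-\chi^w=\big((1-\chi)/p\big)^wp^w+h^{1/2}\mathsf b^w,\qquad\mathsf b\in S(0),
\]
so $(1-\chi^w)G$ is negligible. Hence $G$ itself satisfies \eqref{semi1} and \eqref{semi2}.

Undoing the dilation multiplies both bounds by $\lambda^{-d/(2(d+3))}$. This gives the upper bound in Theorem \ref{lorentz}, together with
\[
\|W\Pi^V_\lambda\|_{\fS^{2(d+3)}}\lesssim\lambda^{-\frac1{2(d+3)}}\|W\|_{d+3}.
\]
By H\"older's inequality for traces,
\[
\int|W|^2\sum_j\nu_j|f_j|^2\,dx\le\|\nu\|_{\ell^{(d+3)/(d+2)}}\|W\Pi_\lambda^V\|_{\fS^{2(d+3)}}^2 .
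\]
The estimate in Theorem \ref{ons} follows, since $(q_\circ/2)'=(d+3)/2$.
\end{proof}

\subsection{A normal form}
We turn to Theorem \ref{semi}. Fix a small $\ec>0$ depending only on $d$. Fix also a real $\phi_0\in C_c^\infty(\{|v|<2\})$ on $\R^d$ with $\phi_0=1$ for $|v|\le1$.

By a partition of unity, we may suppose that $\chi$ is supported in a ball of small fixed radius about a point $z_0$ of the original support. If $|p(z_0)|>c_0$, then $\chi^wG$ is negligible, as one sees by using $\chi/p$ as above. So assume that the inequalities \eqref{nondeg} hold at $z_0$.

We may conjugate by translations, modulations, linear changes of variables with bounded matrix and inverse, and multiplication by $e^{i|x|^2/2h}$. These operations preserve \eqref{class}, \eqref{semi1}, and \eqref{semi2}. The last one replaces $p(x,\xi)$ by $p(x,\xi+x)$. Thus we can arrange that
\[
z_0=0,\qquad\partial_\xi^2p(0)=I,\qquad F:=\partial_xp(0)\ \text{ satisfies }\ |F|\sim1.
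\]

Let $p_0=p(0)+\nabla p(0)\cdot z+|\xi|^2/2$ and $f=p-p_0$. On the set $|x|\le2\rho^2$, $|\xi|\le2\rho$, Taylor's formula and \eqref{class} give
\[
f=O(\rho^3),\qquad\partial_\xi f=O(\rho^2),\qquad|\partial_\xi^2f|+|\partial_xf|=O(\rho).
\]
Hence $\tilde p=p_0+\phi_0(x/\rho^2)\phi_0(\xi/\rho)f$ satisfies $\partial_\xi^2\tilde p=I+O(\rho)$ and $\partial_x\tilde p=F+O(\rho)$ everywhere. These bounds are uniform in $z_0$. We fix $\rho$ small, and then take the partition so fine that $\tilde p=p$ on a fixed neighborhood of $\supp\chi$. Then $\|\tilde p^w\chi^wG\|_{2\to2}\lesssim h$.

From now on we write $p$ for $\tilde p$. It satisfies, on all of $\R^{2d}$,
\begin{equation}\label{nf}
\begin{gathered}
|\partial_x^\alpha\partial_\xi^\beta p|\lesssim h^{-(|\alpha|-2)_+/2}\quad(|\alpha|+|\beta|\ge2),\\
|\partial_\xi^2p-I|\le\ec,\qquad|\partial_xp-F|\le\ec|F|,\qquad|\partial_\xi p-\xi|\lesssim1.
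\end{gathered}
\end{equation}
The operator $P=p^w$ is self-adjoint, being a bounded symmetric perturbation of $p_0^w$. Let $\tau_\circ$ be a dyadic constant which is small in terms of the constants in \eqref{nf}.

Choose $\Psi$ on $\R$ with $\Psi(E)\sim\jb E^{-2}$ and Fourier support in $[-1,1]$. For instance, convolve $\jb E^{-2}$ with a nonzero, nonnegative Schwartz function with such Fourier support. Set
\[
T=\Psi(\tau_\circ P/h)^{1/2}.
\]
Since $\|P\chi^wG\|_{2\to2}\lesssim h$, we have $\chi^wG=TL$ with $\|L\|_{2\to2}\lesssim1$.

\subsection{Decomposition in velocity}
Let $a_\circ\in[h^{1/3},2h^{1/3})$ and $a^\circ\sim1$ be dyadic numbers, with $|\partial_\xi p|\le a^\circ/2$ on $\supp\chi$. Let $\D$ be the set of dyadic numbers in $[a_\circ,a^\circ]$. Write $\phi_0(v)-\phi_0(2v)$ as a finite sum of real smooth functions $\phi$. We arrange that each of them satisfies, for some $\omega$ with $1/2\le|\omega|\le2$,
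\begin{equation}\label{sector}
\supp\phi\subset\{v:1/2\le|v|\le2,\ |v-\omega|\le|\omega|/100\}.
\end{equation}
Using the left (Kohn--Nirenberg) quantization, we define
\[
Q_a=\phi(\partial_\xi p/a)(x,hD),\qquad Q_\circ=\phi_0(2\partial_\xi p/a_\circ)(x,hD).
\]
The symbol of $Q_\circ+\sum_\phi\sum_{a\in\D}Q_a$ is $\phi_0(\partial_\xi p/a^\circ)$, which equals one near $\supp\chi$. So $\chi^wG$ differs from $(Q_\circ+\sum_\phi\sum_aQ_a)TL$ by a negligible operator. It therefore suffices to prove \eqref{semi1} and \eqref{semi2} for
\[
Q_\circ T\qquad\text{and}\qquad\sum_{a\in\D}Q_aT,
\]
where $\phi$ is now \emph{fixed}.

For $2\le s<\infty$ let
\[
\nn{\mathcal T}=\sup\big\{\|W_1\mathcal TW_2\|_{\fS^s}:W_j\text{ simple functions},\ \|W_j\|_s\le1\big\}.
\]
If $1/q=1/2-1/s$, then $\|\mathcal T\|_{q'\to q}\le\nn{\mathcal T}$. Complex interpolation between the Hilbert--Schmidt norm and the operator norm gives
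\begin{equation}\label{interp}
\nn{\mathcal T}\le\|\mathcal T\|_{2\to2}^{1-2/s}\|\mathcal T\|_{1\to\infty}^{2/s}.
\end{equation}
Finally, set
\[
U(x)=\min_\xi p(x,\xi),\qquad\Omega_a=\{x:a^2/32\le-U(x)\le5a^2\}.
\]

\begin{prop}\label{key}
Let $d+1<s<\infty$, $\theta=\frac{d-1}s$, and $\sigma=\frac12-\frac{d+3}{2s}$. There is $c>0$ such that, for $a,b\in\D$ with $b\le a$,
\begin{align}
\nn{Q_bT^2Q_a^*}&\lesssim h^{-\theta}(ab)^\sigma(b/a)^c,\label{key1}\\
\nn{1_{\R^d\setminus\Omega_a}Q_aT^2Q_a^*}&\lesssim h^{-\theta}a^{2\sigma}(a_\circ/a)^c,\label{key2}\\
\nn{Q_\circ T^2Q_\circ^*}&\lesssim h^{-\theta}a_\circ^{2\sigma}.\label{key3}
\end{align}
\end{prop}

\subsection{Proof of Theorem \ref{semi}}
We assume Proposition \ref{key}. Put $T_a=h^{\theta/2}a^{-\sigma}Q_aT$. By \eqref{key1} and its adjoint,
\begin{equation}\label{ao}
\nn{T_bT_a^*}\lesssim\min(a/b,b/a)^c,\qquad a,b\in\D.
\end{equation}
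Expanding the square, we get $\|\sum_aT_a^*g_a\|_2^2\lesssim\sum_a\|g_a\|_{q'}^2$, where $1/q=1/2-1/s$. By duality, the functions $u_a=Q_aTf$ satisfy
\begin{equation}\label{besov}
\sum_{a\in\D}a^{-2\sigma}\|u_a\|_q^2\lesssim h^{-\theta}\|f\|_2^2.
\end{equation}

We use \eqref{besov} with $1/s=1/(d+3)\pm\epsilon$ for a small fixed $\epsilon>0$. Call the corresponding exponents $q_\pm$; then $\sigma=\mp\delta$ with $\delta=(d+3)\epsilon/2$. Since $L^{q_\circ,r}=(L^{q_-},L^{q_+})_{1/2,r}$, the discrete $J$-method \cite[Chapters 3 and 5]{BL} gives
\[
\Big\|\sum_au_a\Big\|_{L^{q_\circ,r}}\lesssim
\big\|(a^{\delta}\|u_a\|_{q_+})_a\big\|_{\ell^r}^{1/2}\,
\big\|(a^{-\delta}\|u_a\|_{q_-})_a\big\|_{\ell^r}^{1/2}.
\]
Since $\#\D\sim|\log h|$, this and \eqref{besov} prove \eqref{semi1} for $\sum_aQ_aT$. The same argument with a single term and \eqref{key3} treats $Q_\circ T$.

For \eqref{semi2} we take $s=d+3$, so that $\sigma=0$. Recall that $\|\mathcal T\|_{\fS^{2s}}^2=\|\mathcal T\mathcal T^*\|_{\fS^s}$. By \eqref{key3}, \eqref{key2}, and the triangle inequality, both $Q_\circ T$ and $\sum_a1_{\R^d\setminus\Omega_a}Q_aT$ satisfy \eqref{semi2}.

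It remains to bound $\sum_aW_aT_a$, where $W_a=W1_{\Omega_a}$. After splitting $\D$ into boundedly many classes, we may suppose that the sets $\Omega_a$ are disjoint. For fixed $k$, the operators $W_bT_bT_a^*\overline{W_a}$ with $b=2^ka$ then have orthogonal ranges, and so do their adjoints. Hence \eqref{ao} gives
\begin{align*}
\Big\|\sum_aW_aT_a\Big\|_{\fS^{2s}}^2
&\le\sum_{k\in\mathbb Z}\Big(\sum_{b=2^ka}\|W_bT_bT_a^*\overline{W_a}\|_{\fS^s}^s\Big)^{1/s}\\
&\lesssim\sum_{k\in\mathbb Z}2^{-c|k|}\Big(\sum_{b=2^ka}\|W_b\|_s^s\|W_a\|_s^s\Big)^{1/s}\lesssim\|W\|_s^2 .
\end{align*}
This proves \eqref{semi2}. \qed

\section{Asymmetric gain: Proof of Proposition \ref{key}}

For dyadic $\tau\le4\tau_\circ$ and $\zeta\in C_c^\infty(-4,4)$, we set
\[
\Pi_\tau[\zeta]=\int\zeta(t/\tau)e^{-itP/h}\,dt=\tau\widehat\zeta(\tau P/h).
\]
We bound $Q_b\Pi_\tau[\zeta]Q_a^*$ on $L^2$ and from $L^1$ to $L^\infty$, and then apply \eqref{interp}.

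\subsection{Rescaling and wave packets}\label{sec:scale}
For $h\lesssim\tau\le1$, we measure $x$, $\xi$, and $t$ in the units $(h\tau)^{1/2}$, $(h/\tau)^{1/2}$, and $\tau$. The propagator then becomes $e^{-itH}$, where
\[
H=\fp^w(x,D),\qquad\fp(x,\xi)=\frac\tau h\,p\big((h\tau)^{1/2}x,(h/\tau)^{1/2}\xi\big).
\]
Velocities are multiplied by $(\tau/h)^{1/2}$. By \eqref{nf},
\begin{equation}\label{S2}
|\partial_z^\gamma\fp|\le C_\gamma,\qquad|\gamma|\ge2.
\end{equation}
Moreover $\partial_x\partial_\xi\fp=O(\tau)$ and $\partial_x^2\fp=O(\tau^2)$. So
\begin{equation}\label{close}
\big|\nabla_z^2(\fp-|\xi|^2/2)\big|\le2\ec\qquad\text{if }\tau\le4\tau_\circ.
\end{equation}

For $z=(y,\eta)$ let $g_z(x)=\pi^{-d/4}e^{i\eta\cdot x-|x-y|^2/2}$, so that
\[
f=(2\pi)^{-d}\int\langle f,g_z\rangle g_z\,dz.
\]
We use the following theorem of Tataru \cite{Ta} and Koch--Tataru \cite{KT2}; see also \cite[Theorem 1]{MMT}.

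\begin{lem}\label{packets}
Let $\fp$ be a real symbol satisfying \eqref{S2}, with Hamilton flow $\Phi_t$. For $|t|\le2$, the map $\Phi_t$ is bi-Lipschitz and
\[
|\langle e^{-itH}g_z,g_{z'}\rangle|\le C_N\jb{z'-\Phi_tz}^{-N}\quad\text{for every }N.
\]
The constants depend only on $N$, $d$, and the $C_\gamma$.
\end{lem}

\subsection{Two estimates for the propagator}
Since the force does not vanish, a trajectory keeps a small speed $O(a)$ only for a time $O(a)$. The next lemma is the quantum version of this fact.

\begin{lem}\label{escape}
Let $Q=Q_a$ with $a\in\D$, or let $Q=Q_\circ$ and $a=a_\circ$. Then $\|Q\|_{2\to2}\lesssim1$ and $\|Q\|_{2\to\infty}\lesssim(a/h)^{d/2}$. There is a constant $C$ such that, for $Ca\le|t|\le16\tau_\circ$ and every $N$,
\[
\|Qe^{-itP/h}Q^*\|_{2\to2}+\|Qe^{-itP/h}Q^*\|_{1\to\infty}\lesssim h^N.
\]
\end{lem}

\begin{proof}
For fixed $x$, the symbol of $Q$ is supported in a set of measure $O(a^d)$. This gives the $L^2$--$L^\infty$ bound. Since $a\ge h^{1/2}$, \eqref{nf} shows that the symbol has bounded derivatives of all orders after rescaling with $\tau=1$. The $L^2$ bound follows from the Calder\'on--Vaillancourt theorem.

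The symbol is supported in $Z=\{|\partial_\xi p|\le2a\}$. Along a trajectory of $p$, the velocity $v=\partial_\xi p$ satisfies
\[
\dot v=(v\cdot\partial_x)\partial_\xi p-(\partial_\xi^2p)\,\partial_xp,\qquad\text{so}\qquad|\dot v+F|\le3\ec|F|+O(|v|).
\]
Suppose the trajectory starts in $Z$ and $Ca\le|t|\le16\tau_\circ$. Then $|v|\lesssim\tau_\circ$ up to time $t$, and therefore $|v(t)|\ge|F||t|/2-2a\ge3a$. As $\partial_\xi p$ is Lipschitz, the image of $Z$ under the flow is at distance $\gtrsim a\ge h^{1/3}$ from $Z$.

Now rescale with $\tau=1$, keeping the notation $Q$ and $Z$. The separation becomes
\[
\dist(z_1,Z)+|z_2-\Phi_tz_1|+\dist(z_2,Z)\gtrsim h^{-1/6}\quad\text{for all }z_1,z_2.
\]
Integration by parts gives the usual bound
\[
|\langle Qg_z,g_{z'}\rangle|\lesssim\jb{z-z'}^{-N}\jb{\dist(z,Z)}^{-N}.
\]
Composing the three phase space kernels and using Lemma \ref{packets}, we find
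\[
|\langle Qe^{-itH}Q^*g_z,g_{z'}\rangle|\lesssim h^N\jb{z'-\Phi_tz}^{-N}.
\]
Schur's test gives the $O(h^N)$ bound on $L^2$.

In the original variables $|\xi|\lesssim1$ on $Z$. So $(hD)^\alpha Q$ has a symbol of the same type and support as $Q$. The same bound therefore holds with any number of derivatives on both sides, and Sobolev embedding gives the $L^1$--$L^\infty$ estimate.
\end{proof}

Integrating in $t$, we obtain
\begin{equation}\label{easy}
\|Q\Pi_\tau[\zeta]Q^*\|_{2\to2}\lesssim\min(\tau,a),\qquad
\|Q\Pi_\tau[\zeta]Q^*\|_{1\to\infty}\lesssim\min(\tau,a)(a/h)^d.
\end{equation}

The second estimate is where the common direction $\omega$ in \eqref{sector} is used. We prove it in Section \ref{sec:kernel}.

\begin{lem}\label{kernel}
Let $\psi$ be smooth and supported in $\{1/2\le|t|\le2\}$. Let $a,b\in\D$ and $\tau\le4\tau_\circ$. Put $A=a(\tau/h)^{1/2}$ and $B=b(\tau/h)^{1/2}$, and suppose $1\le B\le A\le B^5$. Then
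\[
|Q_b\Pi_\tau[\psi]Q_a^*(x,y)|\lesssim\|\psi\|_{C^2}(h\tau)^{-\frac{d-1}2}(ab)^{-\frac12}.
\]
Suppose in addition that $a=b$, and that at the given $x$ we have $|p(x,\xi)|\gtrsim a^2$ whenever $a/2\le|\partial_\xi p(x,\xi)|\le2a$. Then the right hand side may be multiplied by $A^{-1}$.
\end{lem}

\subsection{Proof of Proposition \ref{key}}
Choose real even functions $\zeta_1,\zeta_2\in C_c^\infty(-2,2)$ such that $\zeta_\circ=\zeta_1*\zeta_2$ is supported in $(-2,2)$ and equals one on $[-1,1]$. Let $\psi_\circ=\zeta_\circ-\zeta_\circ(2\,\cdot)$. Since $\Psi=(2\pi)^{-1}\Psi*\widehat{\zeta_\circ}$, we have
\begin{equation}\label{average}
T^2=\frac1{2\pi\tau_\circ}\int\Psi(E)\,\Pi^E_{\tau_\circ}[\zeta_\circ]\,dE,
\end{equation}
where $\Pi^E$ is formed with $p-hE/\tau_\circ$ in place of $p$. Adding a constant to $p$ changes neither \eqref{nf} nor the operators $Q_a$, $Q_\circ$. So for \eqref{key1} and \eqref{key3} we may replace $T^2$ by $\Pi_{\tau_\circ}[\zeta_\circ]$.

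Let
\[
\kappa=1-\frac{d+1}s,\qquad\fm(u)=\min(u^\kappa,u^{-\theta}).
\]
Both $\kappa$ and $\theta$ are positive; for $\theta$, this is where $d\ge2$ is needed. Since $1-2/s=\kappa+\theta$ and $\sigma=\kappa/2-1/s$, \eqref{interp} shows that the two bounds
\begin{equation}\label{pair}
\|\mathcal T\|_{2\to2}\lesssim\big(\min(\tau,a)\min(\tau,b)\big)^{\frac12},\qquad
\|\mathcal T\|_{1\to\infty}\lesssim(h\tau)^{-\frac{d-1}2}(ab)^{-\frac12}
\end{equation}
imply
\begin{equation}\label{piece}
\nn{\mathcal T}\lesssim h^{-\theta}(ab)^\sigma\,\fm(\tau/a)^{\frac12}\,\fm(\tau/b)^{\frac12}.
\end{equation}
By \eqref{easy} and $a_\circ^3\sim h$, the operator $Q_\circ\Pi_{\tau_\circ}[\zeta_\circ]Q_\circ^*$ satisfies \eqref{pair} with $\tau=a=b=a_\circ$. This proves \eqref{key3}.

\subsubsection*{Equal speeds}
We claim that, for $a_\circ\le\tau\le\tau_\circ$ and fixed $\zeta\in C_c^\infty(-4,4)$,
\begin{equation}\label{diag}
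\nn{Q_a\Pi_\tau[\zeta]Q_a^*}\lesssim h^{-\theta}a^{2\sigma}\min(1,\tau/a)^\kappa.
\end{equation}
Let $\tau_a$ be the largest dyadic number not exceeding $h/a^2$. Note that $\tau_a\le a_\circ$. On the support of $\zeta(t/\tau)$,
\begin{equation}\label{timedec}
1=\zeta_\circ(t/\tau_a)+\sum_{\tau_a<\tau'\le4\tau}\psi_\circ(t/\tau').
\end{equation}
We decompose $Q_a\Pi_\tau[\zeta]Q_a^*$ accordingly. The first piece satisfies \eqref{pair} with $b=a$ and time scale $\tau_a$. This follows from \eqref{easy}, since
\[
\tau_a(a/h)^d\sim(h\tau_a)^{-\frac{d-1}2}a^{-1}.
\]
Each other piece satisfies \eqref{pair} with time scale $\tau'$, by \eqref{easy} and Lemma \ref{kernel}. Summing \eqref{piece} gives \eqref{diag}.

\subsubsection*{Proof of \eqref{key1}}
The operators $\Pi_\tau[\zeta_j]$ are self-adjoint, and
\[
\Pi_\tau[\zeta_j]\Pi_\tau[\zeta_k]=\tau\Pi_\tau[\zeta_j*\zeta_k].
\]
Let $\mathcal N$ denote either $\|\cdot\|_{2\to2}$ or $\nn\cdot$. The $TT^*$ identity and H\"older's inequality in Schatten classes give
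\begin{equation}\label{CS}
\mathcal N\big(Q_b\Pi_\tau[\zeta_\circ]Q_a^*\big)^2\le
\mathcal N\big(Q_b\Pi_\tau[\zeta_1*\zeta_1]Q_b^*\big)\,
\mathcal N\big(Q_a\Pi_\tau[\zeta_2*\zeta_2]Q_a^*\big).
\end{equation}

Let $\tau_*$ be the largest dyadic number not exceeding $\min(\sqrt{ab},\tau_\circ)$. We write
\[
\Pi_{\tau_\circ}[\zeta_\circ]=\Pi_{\tau_*}[\zeta_\circ]+\sum_{\tau_*<\tau\le\tau_\circ}\Pi_\tau[\psi_\circ].
\]
For the first term, \eqref{CS} and \eqref{diag} give
\[
\nn{Q_b\Pi_{\tau_*}[\zeta_\circ]Q_a^*}\lesssim h^{-\theta}(ab)^\sigma(\tau_*/a)^{\kappa/2}\le h^{-\theta}(ab)^\sigma(b/a)^{\kappa/4}.
\]

In the remaining terms $\tau>\sqrt{ab}$. As $b^3\ge h$, the parameters of Lemma \ref{kernel} satisfy
\[
B^2\ge\tau/b\ge(a/b)^{1/2}=(A/B)^{1/2}.
\]
Thus $1\le B\le A\le B^5$, and $Q_b\Pi_\tau[\psi_\circ]Q_a^*$ satisfies the second bound in \eqref{pair}. It satisfies the first by \eqref{CS} and \eqref{easy}, because $\Pi_\tau[\psi_\circ]=\Pi_\tau[\zeta_\circ]-\Pi_{\tau/2}[\zeta_\circ]$. By \eqref{piece}, these terms contribute at most a constant times
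\[
h^{-\theta}(ab)^\sigma\sum_{\tau>\sqrt{ab}}(b/\tau)^{\theta/2}\lesssim h^{-\theta}(ab)^\sigma(b/a)^{\theta/4}.
\]
This proves \eqref{key1}.

\subsubsection*{Proof of \eqref{key2}}
We return to \eqref{average}. The integral of $\Psi$ over $|E|>h^{-1/6}$ is $O(h^{1/6})=O((a_\circ/a)^{1/2})$. So this range is handled by \eqref{diag}.

Let $|E|\le h^{-1/6}$, so that $h|E|/\tau_\circ\le a^2/64$ for small $h$. By \eqref{nf},
\[
|\partial_\xi p|^2/4\le p-U\le|\partial_\xi p|^2.
\]
If $x\notin\Omega_a$ and $a/2\le|\partial_\xi p|\le2a$, it follows that $|p|\ge a^2/32$, and hence $|p-hE/\tau_\circ|\ge a^2/64$.

We repeat the proof of \eqref{diag}, now using the second part of Lemma \ref{kernel}. The piece of \eqref{timedec} with time scale $\tau'$ gains the factor $(h/(a^2\tau'))^{1/s}$. This holds trivially for the first piece, where the factor is $\sim1$. With $c'=\min(1/s,\kappa/2)$, the sum is at most a constant times
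\[
h^{-\theta}a^{2\sigma}(h/a^3)^{c'}\sum_{\tau'}(a/\tau')^{c'}\fm(\tau'/a)\lesssim h^{-\theta}a^{2\sigma}(a_\circ/a)^{3c'}.
\]
This completes the proof of Proposition \ref{key}. \qed

\section{Kernel estimate: Proof of Lemma \ref{kernel}}\label{sec:kernel}

In this section we use the rescaled variables of Section \ref{sec:scale}. Thus \eqref{S2} and \eqref{close} hold, and $1/2\le|t|\le2$.

\subsection{The action}
By \eqref{close} and the variational equation, the differential of $\Phi_t$ is within $O(\ec)$ of that of the free flow. By \eqref{S2}, its higher derivatives are bounded. So the map which sends initial data to the pair of final and initial positions is a global diffeomorphism, and its inverse has bounded derivatives of all positive orders.

Hence a unique trajectory goes from $y$ to $x$ in time $t$. Let $\eta$ and $\xi$ be its initial and final momenta, $S$ its action, and $\cE$ its energy. These are smooth functions of $(t,x,y)$, and
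\begin{equation}\label{HJ}
\partial_xS=\xi,\qquad\partial_yS=-\eta,\qquad-\partial_tS=\cE=\fp(x,\xi)=\fp(y,\eta).
\end{equation}
The derivatives $\partial^\gamma_{x,y}S$ with $|\gamma|\ge2$ are bounded, and
\[
M:=(\partial_{x_j}\partial_{y_k}S)_{j,k}=-t^{-1}I+O(\ec).
\]

Let $v=\partial_\xi\fp(x,\xi)$ and $w=\partial_\xi\fp(y,\eta)$ be the final and initial velocities. In this section a dot means $\partial_t$ with $x$ and $y$ \emph{fixed}. Differentiating the last identities of \eqref{HJ} in $x$ and $y$, we obtain
\begin{equation}\label{dots}
\dot\xi=Mw,\qquad\dot\eta=M^\intercal v,\qquad\dot\cE=v\cdot Mw.
\end{equation}
In particular,
\begin{equation}\label{dotv}
\dot v=-t^{-1}w+O(\ec|w|),\qquad\dot w=O(|v|),
\end{equation}
with constants depending only on $d$.

\subsection{The amplitude}
Write the kernel of $e^{-itH}$ as $K=e^{iS}\fa$. For Schr\"odinger operators, such a representation with bounded amplitude is due to Fujiwara \cite{Fu}. We also need to know that the time derivative of $\fa$ is controlled by just one of the two velocities, which will be the smaller one.

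Let $\cF$ be the family consisting of all $\partial_{x,y}^\gamma\fa$, and of $\partial_{x,y}^\gamma S$ with $|\gamma|\ge2$.

\begin{lem}\label{amp}
Each $f\in\cF$ is smooth and satisfies
\[
|f|\lesssim1,\qquad|\dot f|\lesssim\jb v,\qquad|\ddot f|\lesssim\jb v^2+|w|.
\]
\end{lem}

\begin{proof}
We start from the formula
\[
K(t,x,y)=(2\pi)^{-2d}\iint\langle e^{-itH}g_z,g_{z'}\rangle\,g_{z'}(x)\overline{g_z(y)}\,dz\,dz'.
\]
Fix $(t,x_0,y_0)$, with momenta $\xi_0,\eta_0$. Let $y_1$ and $x_1$ be the position components of $z$ and $z'$. The bi-Lipschitz properties above give
\[
\Delta:=|z-(y_0,\eta_0)|+|z'-(x_0,\xi_0)|\lesssim|y_1-y_0|+|x_1-x_0|+|z'-\Phi_tz|.
\]
Multiply the integrand by $e^{-i\xi_0\cdot x+i\eta_0\cdot y}$. By Lemma \ref{packets}, each $(x,y)$-derivative of the product at $(x_0,y_0)$ is $O(\jb\Delta^{-N})$. Thus $e^{-i\xi_0\cdot x+i\eta_0\cdot y}K$ has bounded derivatives at that point. The function $S-\xi_0\cdot x+\eta_0\cdot y$ has vanishing gradient there, and bounded higher derivatives. This proves $|f|\lesssim1$. Derivatives in $t$ only introduce polynomial growth in $z$, so $K$ is smooth in all variables.

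For $Z=(X,Y)\in\R^{2d}$ we write
\begin{equation}\label{Gamma}
\begin{gathered}
K(t,x+X,y+Y)=e^{i(S+\xi\cdot X-\eta\cdot Y)}\,\Gamma(Z),\\
\Gamma(Z)=\fa(t,(x,y)+Z)\exp\Big(i\int_0^1(1-u)\nabla_{x,y}^2S(t,(x,y)+uZ)[Z,Z]\,du\Big).
\end{gathered}
\end{equation}
Here $S,\xi,\eta$ in the first line are evaluated at $(t,x,y)$. Note that $|\partial_Z^\gamma\Gamma|\lesssim\jb Z^{|\gamma|}$. Similarly,
\[
\fp(x+X,\xi+\Xi)=\cE+\partial_x\fp(x,\xi)\cdot X+v\cdot\Xi+\mathfrak r(X,\Xi),
\]
where $\mathfrak r$ is the second order Taylor remainder in integral form. We insert both expressions in the equation $i\partial_tK=H_xK$ and evaluate at $Z=0$. The term $\cE$ cancels by \eqref{HJ}, and the term linear in $X$ vanishes. We are left with
\begin{equation}\label{transport}
\begin{gathered}
\dot\fa=-v\cdot\partial_x\fa-iR,\\
R=(2\pi)^{-d}\iint e^{-iX\cdot\Xi}\,\mathfrak r(X/2,\Xi)\,\Gamma(X,0)\,dX\,d\Xi.
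\end{gathered}
\end{equation}

Call an amplitude $\mathsf b(X,\Xi)$ \emph{admissible} if, for some $k$,
\[
|\partial_X^\alpha\partial_\Xi^\beta\mathsf b|\lesssim\jb X^{k+|\alpha|}\jb\Xi^2\quad\text{for all }\alpha,\beta.
\]
In that case the oscillatory integral $\iint e^{-iX\cdot\Xi}\mathsf b\,dX\,d\Xi$ is $O(1)$. To see this, first integrate by parts in $X$ to gain $\jb\Xi^{-d-3}$, and then in $\Xi$ to gain a sufficiently high power of $\jb X^{-1}$. The amplitude of $R$ and all its $(x,y)$-derivatives are admissible. Hence $\partial_{x,y}^\gamma R=O(1)$.

Now differentiate \eqref{transport} and the equation $\dot S=-\fp(x,\partial_xS)$ in $(x,y)$. For each $f\in\cF$ we get
\begin{equation}\label{fdot}
\dot f=-v\cdot\partial_xf+f^\sharp.
\end{equation}
Here $f^\sharp$ is a polynomial in members of $\cF$, in the functions $(\partial_z^\gamma\fp)(x,\xi)$ with $|\gamma|\ge2$, and in the $\partial_{x,y}^\gamma R$. This proves $|\dot f|\lesssim\jb v$.

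Next apply $\partial_t$ to the amplitude of $\partial_{x,y}^\gamma R$. If it falls on the argument $\xi$ in $\mathfrak r$, it produces $\dot\xi=O(|w|)$. Otherwise it falls on a member of $\cF$ evaluated at $(t,x+uX,y)$ with $0\le u\le1$. Since $v$ is Lipschitz in $x$, this produces $O(\jb v\jb X)$. So the result is $\jb v+|w|$ times an admissible amplitude. It follows that $\partial_tf^\sharp=O(\jb v+|w|)$. The bound on $\ddot f$ now follows from \eqref{fdot} and \eqref{dotv}.
\end{proof}

\subsection{Proof of Lemma \ref{kernel}}
Fix $x$ and $y$. We may assume that $\|\psi\|_{C^2}\le1$, and that $\psi$ is supported in a closed interval $I\subset\{1/2\le|t|\le2\}$ of small fixed length. Put
\[
\phi_1=\phi\big(\partial_\xi\fp(x,\cdot)/B\big),\qquad\phi_2=\phi\big(\partial_\xi\fp(y,\cdot)/A\big).
\]
By \eqref{nf} and $b\lesssim1$, the function $\phi_1$ is supported in a ball of radius $O(B)$, and $\partial^\beta\phi_1=O(B^{-|\beta|})$. The same holds for $\phi_2$ with $A$ in place of $B$.

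Since $Q_a$ and $Q_b$ are left quantizations, the kernel to be estimated equals $\tau(h\tau)^{-d/2}\int\psi(t)k(t)\,dt$, where by \eqref{Gamma}
\[
k(t)=e^{iS}\big[\phi_1(\xi+D_X)\phi_2(\eta-D_Y)\Gamma\big](0).
\]
Let $\Lambda=(AB)^{1/2}$. Then $\tau(h\tau)^{-d/2}\Lambda^{-1}=(h\tau)^{-(d-1)/2}(ab)^{-1/2}$. So we have to show
\begin{equation}\label{goal}
\Big|\int\psi k\,dt\Big|\lesssim\Lambda^{-1},
\end{equation}
and the same with $\Lambda^{-2}$ under the additional hypothesis.

\subsubsection*{Expansion of the cutoffs}
We replace $\Gamma$ by its Taylor polynomial of degree two. The error is $O(|Z|^3\jb Z^3)$. The two multipliers have convolution kernels of size $O(B^d\jb{BX}^{-N})$ and $O(A^d\jb{AY}^{-N})$. Hence
\[
k=e^{iS}g+O(B^{-3}),\qquad g=\sum_{|\alpha|+|\beta|\le2}f_{\alpha\beta}\,\partial^\alpha\phi_1(\xi)\,\partial^\beta\phi_2(\eta),
\]
where the $f_{\alpha\beta}$ are polynomials in members of $\cF$. We have $B^{-3}\le\Lambda^{-1}$ because $A\le B^5$, and $B^{-3}\le\Lambda^{-2}$ if $A=B$. So the error is acceptable, and it remains to bound $\int e^{iS}\psi g\,dt$.

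\subsubsection*{The support in time}
By \eqref{sector}, the function $\psi g$ is supported in
\[
J=\big\{t\in I:|v/B-\omega|\le|\omega|/100,\ \ |w/A-\omega|\le|\omega|/100\big\}.
\]
Assume $J\ne\emptyset$, and let $J^*$ be its convex hull. By \eqref{dotv} and Gronwall's inequality, $|v|+|w|\lesssim A$ on $I$. Since $I$ is short, $|w/A-\omega|\le|\omega|/50$ on all of $I$. Then \eqref{dotv} gives
\[
|t\dot v/A+\omega|\le|\omega|/20\quad\text{on }I.
\]
So $v\cdot\omega/|\omega|$ is monotone, with derivative of size at least $|\dot v|/2\sim A$. Between the endpoints of $J^*$ it changes by at most $B|\omega|/50$. Hence $\int_{J^*}|\dot v|\,dt\le B|\omega|/25$. This bounds the length of $J^*$, and shows that $|v/B-\omega|\le|\omega|/20$ on $J^*$. Together with \eqref{dots}, we conclude that
\begin{equation}\label{curv}
|J^*|\lesssim B/A,\qquad|\dot\cE|\sim\Lambda^2\quad\text{on }J^*.
\end{equation}

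If $A>B^3$, then $B/A\le\Lambda^{-1}$. In this case \eqref{goal} follows from \eqref{curv}, since $g=O(1)$.

\subsubsection*{The case $A\le B^3$}
On $J^*$, \eqref{dots}, \eqref{dotv}, and Lemma \ref{amp} give
\[
|\dot\xi|\lesssim A,\qquad|\dot\eta|\lesssim B,\qquad|\ddot\xi|+|\ddot\eta|\lesssim AB,\qquad|\ddot\cE|\lesssim A^2+AB^2.
\]
They also give $|\dot f_{\alpha\beta}|\lesssim B$ and $|\ddot f_{\alpha\beta}|\lesssim B^2+A$. Since $B\le\Lambda$ and $A/B\le\Lambda$, it follows that
\begin{equation}\label{symb}
|\ddot\cE|\lesssim\Lambda^3,\qquad|\partial_t^j(\psi g)|\lesssim\Lambda^j\quad(j=0,1,2).
\end{equation}

The operator $\mathcal L=(\Lambda^2+\cE^2)^{-1}(\Lambda^2+i\cE\partial_t)$ satisfies $\mathcal Le^{iS}=e^{iS}$. We integrate by parts twice. By \eqref{curv} and \eqref{symb},
\[
\Big|\int e^{iS}\psi g\,dt\Big|\le\int\big|(\mathcal L^\intercal)^2(\psi g)\big|\,dt\lesssim\int_{\supp(\psi g)}\jb{\cE/\Lambda}^{-2}\,dt.
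\]
The function $\cE/\Lambda$ is monotone on $J^*$ with derivative of size $\Lambda$. So the last integral is $O(\Lambda^{-1})$, which proves \eqref{goal}.

Under the additional hypothesis, $|\cE|=|\fp(x,\xi)|\gtrsim A^2=\Lambda^2$ on $\supp(\psi g)$. The integral is then $O(\Lambda^{-2})$. \qed

\section{Lower bounds}

We now take $V=|x|^2$ and $\lambda=2N+d$, which we may assume to be large.

\subsection{The Lorentz exponent}
We superpose eigenfunctions concentrated on tubes normal to the turning sphere. The individual examples are of the type found in \cite[Section 5]{KT}.

Let $\mathfrak h_k$ be the normalized Hermite functions on $\R$, and let $\nu=2k+1$. We use the classical asymptotic formula (see \cite{AW,Mu})
\begin{equation}\label{PR}
\mathfrak h_k(t)=\sqrt{2/\pi}\,(\nu-t^2)^{-\frac14}\Big(\cos\big(\Theta(\nu,t)-\tfrac\pi4\big)+O\big(\nu^{\frac12}(\nu-t^2)^{-\frac32}\big)\Big).
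\end{equation}
It holds for $0\le t\le\sqrt\nu-\nu^{-1/6}$, with $\Theta(\nu,t)=\int_t^{\sqrt\nu}(\nu-u^2)^{1/2}du$.

Let $K$ be dyadic with $1\le K\le\lambda^{1/4}$. Let $\mathcal A_K$ be the set of $\alpha\in\mathbb N_0^{d-1}$ whose entries are even and lie in $[K,2K]$. Write $x=(x_1,x')$, and let $\mathfrak h_\alpha(x')$ be the product Hermite function. Then
\[
f_K(x)=(\#\mathcal A_K)^{-\frac12}\sum_{\alpha\in\mathcal A_K}\operatorname{sgn}\mathfrak h_\alpha(0)\,\mathfrak h_{N-|\alpha|}(x_1)\,\mathfrak h_\alpha(x')
\]
is a unit vector in the range of $\Pi_\lambda$.

Fix a small $\epsilon>0$. For even $k\ge2$ we have $|\mathfrak h_k(0)|\sim k^{-1/4}$ and $\mathfrak h_k'(0)=0$. So the differential equation for $\mathfrak h_k$ gives
\[
\operatorname{sgn}\mathfrak h_\alpha(0)\,\mathfrak h_\alpha(x')\sim K^{-\frac{d-1}4}\qquad\text{for }|x'|\le\epsilon K^{-1/2}.
\]

Let $\mu=\epsilon^2K^{-2}$ and $x_1\in I_K:=\sqrt\lambda\,[1-2\mu,1-\mu]$. The relevant values of $\nu$ are $\lambda+O(K)$, so $\nu-x_1^2\sim\lambda\mu$. The $O$-term in \eqref{PR} is therefore $O(\epsilon^{-3}\lambda^{-1/4})$. Moreover,
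\[
\partial_\nu\Theta=\tfrac12\arccos(x_1/\sqrt\nu)=O(\sqrt\mu),\qquad\text{so}\qquad\Theta(\nu,x_1)=\Theta(\lambda,x_1)+O(\epsilon).
\]
On $I_K$, the function $\Theta(\lambda,\cdot)$ has derivative of size $\sqrt{\lambda\mu}$ and total variation $\sim\lambda\mu^{3/2}$, which is large. Thus $\cos(\Theta(\lambda,x_1)-\pi/4)\ge1/2$ on a fixed proportion of $I_K$. We obtain disjoint sets $E_K$ with
\[
|E_K|\sim\lambda^{\frac12}K^{-\frac{d+3}2},\qquad f_K\gtrsim\lambda^{-\frac14}K^{\frac{d+1}4}\quad\text{on }E_K.
\]
Consequently, $g_K=|E_K|^{-1/q_\circ'}1_{E_K}$ satisfies
\[
\|\Pi_\lambda g_K\|_2\ge\langle g_K,f_K\rangle\gtrsim\lambda^{-\frac1{2(d+3)}}.
\]

Take any $n$ of these values of $K$. Averaging over signs, we find $g=\sum\pm g_K$ with
\[
\|\Pi_\lambda g\|_2\gtrsim n^{\frac12}\lambda^{-\frac1{2(d+3)}}.
\]
Since the measures $|E_K|$ are comparable to a geometric sequence, $\|g\|_{L^{q_\circ',r'}}\lesssim n^{1/r'}$. By duality,
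\[
\|\Pi_\lambda\|_{L^2\to L^{q_\circ,r}}\gtrsim n^{\frac1r-\frac12}\lambda^{-\frac1{2(d+3)}}.
\]
We choose $n=1$ if $r\ge2$, and $n\sim\log\lambda$ if $r<2$. This completes the proof of Theorem \ref{lorentz}.

\subsection{The Schatten exponent}
Let $f_1,\dots,f_n$ be an orthonormal basis of the range of $\Pi_\lambda$, so that $n\sim\lambda^{d-1}$. Since $\int|x|^2|f_j|^2dx\le\lambda$, each $f_j$ has at least half of its mass in the ball $|x|^2\le2\lambda$. H\"older's inequality on this ball gives
\[
\Big\|\sum_j|f_j|^2\Big\|_{q_\circ/2}\gtrsim n\lambda^{-\frac d{d+3}}\sim\lambda^{-\frac1{d+3}}\,n^{\frac{d+2}{d+3}}.
\]
So the exponent $(d+3)/(d+2)$ cannot be increased. This completes the proof of Theorem \ref{ons}.

\begin{thebibliography}{99}

\bibitem{AW} R. Askey and S. Wainger, \emph{Mean convergence of expansions in Laguerre and Hermite series}, Amer. J. Math. 87 (1965).

\bibitem{BL} J. Bergh and J. L\"ofstr\"om, \emph{Interpolation Spaces}, Springer, 1976.

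\bibitem{FS} R. L. Frank and J. Sabin, \emph{Restriction theorems for orthonormal functions, Strichartz inequalities, and uniform Sobolev estimates}, Amer. J. Math. 139 (2017).

\bibitem{FS2} R. L. Frank and J. Sabin, \emph{Spectral cluster bounds for orthonormal systems and oscillatory integral operators in Schatten spaces}, Adv. Math. 317 (2017).

\bibitem{Fu} D. Fujiwara, \emph{Remarks on convergence of the Feynman path integrals}, Duke Math. J. 47 (1980).

\bibitem{JLR} E. Jeong, S. Lee, and J. Ryu, \emph{Endpoint eigenfunction bounds for the Hermite operator}, arXiv, May 2022.

\bibitem{JLR2} E. Jeong, S. Lee, and J. Ryu, preprint on the two-dimensional endpoint estimate, 2026; cited here after \cite[reference 10]{XZ}.

\bibitem{KT} H. Koch and D. Tataru, \emph{$L^p$ eigenfunction bounds for the Hermite operator}, Duke Math. J. 128 (2005); arXiv:math/0402261.

\bibitem{KT2} H. Koch and D. Tataru, \emph{Dispersive estimates for principally normal pseudodifferential operators}, Comm. Pure Appl. Math. 58 (2005).

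\bibitem{KTZ} H. Koch, D. Tataru, and M. Zworski, \emph{Semiclassical $L^p$ estimates}, Ann. Henri Poincar\'e 8 (2007), 885--916.

\bibitem{MMT} J. Marzuola, J. Metcalfe, and D. Tataru, \emph{Wave packet parametrices for evolutions governed by PDO's with rough symbols}, arXiv:math/0611252.

\bibitem{Mu} B. Muckenhoupt, \emph{Mean convergence of Hermite and Laguerre series. II}, Trans. Amer. Math. Soc. 147 (1970).

\bibitem{Ng} N. N. Nguyen, \emph{Fermionic semiclassical $L^p$ estimates}, arXiv:2205.00722.

\bibitem{Si} B. Simon, \emph{Trace Ideals and Their Applications}, 2nd ed., Amer. Math. Soc., 2005.

\bibitem{Ta} D. Tataru, \emph{Phase space transforms and microlocal analysis}, in Phase Space Analysis of Partial Differential Equations, Vol. II, Scuola Norm. Sup., Pisa, 2004.

\bibitem{XZ} G. Xie and C. Zhang, \emph{Sharp endpoint eigenfunction estimates for the two-dimensional Hermite operator}, arXiv:2608.08423.

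\bibitem{Zw} M. Zworski, \emph{Semiclassical Analysis}, Grad. Stud. Math. 138, Amer. Math. Soc., 2012.

\end{thebibliography}

\end{document}
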